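\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}
\newtheorem*{defi}{Definition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}%
\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BS}{\mathbb S}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\D}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{Spectral gaps of knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

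\begin{abstract}
We prove that hyperbolic knot and link complements in $\BS^3$ which
converge to $\BH^3$ in the sense of Benjamini and Schramm never have a
uniform spectral gap. As a consequence, there is $\delta>0$ such that
every hyperbolic link complement of sufficiently large volume has a
Laplace eigenvalue in $(0,1-\delta]$. In the other direction, we give
knot complements of arbitrarily large volume whose spectral gaps are
bounded away from zero.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper concerns the global geometry of hyperbolic knot and link
complements. All links lie in $\BS^3$, and knots count as links.

Purcell and Souto \cite{PS} asked how one can tell from a hyperbolic
metric that it lives on a knot complement. They found that locally
this is hard to do: many hyperbolic manifolds, among them $\BH^3$
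itself, are geometric limits of knot complements. See \cite{KS,FPS} for
later work on these limits. Answering a question of Brock and Dunfield
\cite{BD}, Kent and Purcell \cite{KP} then found knot complements which
resemble $\BH^3$ at almost every point. To be precise, let $M_{\le\rho}$
be the set of points of $M$ where the injectivity radius is at most
$\rho$. Their manifolds $M_i$ \emph{Benjamini--Schramm converge to
$\BH^3$}, meaning that $\vol((M_i)_{\le\rho})/\vol(M_i)\to0$ for every
$\rho$.

One is thus led to invariants which are not local. The basic ones are
the Cheeger constant $h(M)$ and the \emph{spectral gap} $\lambda_1(M)$,
the bottom of the spectrum of the Laplacian on functions of mean zero.
The spectrum of $\BH^3$ is $[1,\infty)$, and every finite volume
manifold with cusps has $\lambda_1\le1$.

\begin{quest}
How large can the spectral gap of a large knot complement be? Can it
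approach that of $\BH^3$?
\end{quest}

Lackenby \cite{La2} proved that $\lambda_1\to0$ along any sequence of
alternating link complements with volume tending to infinity, and
Futer, Kalfagianni and Purcell \cite{FKP} proved the same for double
coil knots. Both results exploit a special kind of diagram. Our main
theorem applies to all links.

\begin{thm}\label{thm:main}
There is a universal constant $c$ such that every hyperbolic link
complement $M$ satisfies
$$\vol(M_{\le c/h})\ \ge\ e^{-c/h}\vol(M),\qquad\text{where }h=h(M).$$
In particular, if hyperbolic link complements $M_i$ Benjamini--Schramm
converge to $\BH^3$, then $h(M_i)\to0$ and $\lambda_1(M_i)\to0$.
\end{thm}

This separates link complements from hyperbolic manifolds in general.
Indeed, every finite volume hyperbolic 3--manifold has finite covers
which Benjamini--Schramm converge to $\BH^3$ and have a uniform
spectral gap \cite{LLR}. From Theorem \ref{thm:main} we deduce a
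statement with no hypothesis on the injectivity radius.

\begin{thm}\label{thm:gap}
There are $\delta>0$ and $V$ such that every hyperbolic link complement
of volume at least $V$ has a Laplace eigenvalue in $(0,1-\delta]$.
\end{thm}

Our proof does not give a value for $\delta$. The conclusion cannot be
improved to $\lambda_1\to0$:

\begin{thm}\label{thm:expander}
There are hyperbolic knot complements $M_i$ with $\vol(M_i)\to\infty$
and $\inf_i\lambda_1(M_i)>0$.
\end{thm}

Hence, whether $M$ ranges over knot or over link complements,
\begin{equation}\label{eq:limsup}
0<\limsup_{\vol(M)\to\infty}\lambda_1(M)<1 .
\end{equation}
We understand that Lackenby and Souto have announced unpublished
examples in the spirit of Theorem \ref{thm:expander}, and we claim no
priority for it.

The proof of Theorem \ref{thm:main} starts from the obstruction used in
\cite[Theorem 1.3]{PS}, which goes back to Lackenby \cite{La1}. A
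convex set which swallows the link gives rise to an essential planar
surface, and the Gauss--Bonnet theorem then forces the convex set to
come very close to itself. So we try to enclose the thin part of $M$ in
an immersed convex set which has no long self-overlaps. Whenever a long
overlap appears we add the corresponding element to the group and take
the convex hull again, much as in Stallings folding \cite{St}. The new
hull may have new overlaps, and the difficulty is to show that the
process stops before it exhausts $M$. We prove that a hull built from
overlaps of length $D$ has Euler characteristic of order at most $1/D$
times its size. The Cheeger constant gives an inequality in the
opposite direction, and for $D$ much larger than $1/h$ the two together
prevent the hull from growing.

\medskip
\noindent{\bf Organization and overview.} Section \ref{sec:prelim} fixes
notation. In section \ref{sec:proof} we derive Theorems \ref{thm:main}
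and \ref{thm:gap} from two propositions which are proved afterwards.
Section \ref{sec:hulls} contains the estimates on convex hulls, the
central one being Proposition \ref{prop:euler}. They are combined in
section \ref{sec:closure} to construct the convex set. The planar
surface appears in section \ref{sec:planar}, and Theorem
\ref{thm:expander} is proved in section \ref{sec:expander}. Section
\ref{sec:various} lists some questions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hyperbolic 3--manifolds and spectral gaps}\label{sec:prelim}

Hyperbolic 3--manifolds are connected and orientable. We write
$A\lesssim B$ if $A\le cB$ for a universal constant $c$, and $N_\rho Z$
for the closed $\rho$--neighborhood of $Z$. We fix $\mu\in(0,1/2)$ such
that $10\mu$ is a Margulis constant. A \emph{tube} is a compactly
contained component of $\{\inj<\mu\}$.

\subsection{The Cheeger constant}
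Let $P(E)$ be the perimeter of a measurable set $E$; see \cite{Ma}. For
$M$ of finite volume, $h(M)$ is the infimum of $P(E)/\vol(E)$ over all
$E$ with $0<\vol(E)\le\vol(M)/2$. The inequalities of Cheeger and Buser
\cite{Bu,Le} give
\begin{equation}\label{eq:buser}
h(M)^2/4\le\lambda_1(M)\lesssim h(M)+h(M)^2 .
\end{equation}
If $M$ has a cusp then $h(M)\le2$, and the spectrum below $1$ consists
of eigenvalues.

\begin{lem}\label{lem:filling}
Let $M_k$ be obtained from a cusped finite volume manifold $M$ by
filling some or all cusps along slopes whose lengths tend to infinity.
Then $\liminf h(M_k)\ge h(M)$, and
$\limsup\vol((M_k)_{\le\rho})\le\vol(M_{\le\rho+1})$ for every $\rho$.
\end{lem}

\begin{proof}
By Thurston's Dehn filling theorem \cite{Th}, $M_k\to M$ geometrically
and $\vol(M_k)\to\vol(M)$. This gives the second claim. For the first,
let $E_k\subset M_k$ have at most half the volume and bounded ratio
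$P(E_k)/\vol(E_k)$. If $\vol(E_k)$ stays away from $0$, a subsequence
converges to a subset of $M$ with no loss of volume and no gain of
perimeter, and we are done.

Suppose $\vol(E_k)\to0$. Let $Q_k\subset M_k$ be the image of a fixed
large compact core of $M$. The relative isoperimetric inequality in
$Q_k$ gives $\vol(E_k\cap Q_k)=o(P(E_k))$. The radial unit vector field
pointing out of a cusp or tube has divergence at least $2$. Cutting it
off inside $Q_k$, we get $P(E_k)\ge2\vol(E_k)-O(\vol(E_k\cap Q_k))$. So
the ratio is at least $2-o(1)$, and $2\ge h(M)$.
\end{proof}

\subsection{Small subgroups}
In the rest of this section and in sections
\ref{sec:hulls}--\ref{sec:planar}, $M=\BH^3/\Gamma$ is closed and $h$ is
a number with $0<h\le\min\{1,h(M)\}$.

A finitely generated subgroup $H<\Gamma$ is \emph{small} if the convex
hull of its limit set projects to a subset of $M$ of volume at most
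$\vol(M)/2$. Finitely generated subgroups of small groups are small.
By the tameness theorem \cite{Ag2,CG} and the covering theorem
\cite{Ca}, a finitely generated subgroup of $\Gamma$ whose limit set is
not the whole sphere is convex cocompact. This applies to small
subgroups.

\subsection{Hulls and overlaps}
A \emph{chain} is a finite set $X\subset\BH^3$, not contained in a
plane, in which any two points are joined by a sequence of points of
$X$ with steps of length at most $1$. Given a chain $X$ and $H<\Gamma$,
let $C(H)$ be the closed convex hull of $HX$. If $H$ is small, then
$C(H)/H$ is a compact 3--manifold with nonempty boundary, and we set
$$s(H)=\vol\big(N_1C(H)/H\big),\qquad
\chi_-(H)=\max\{0,-\chi(C(H)/H)\}.$$

\begin{defi}
Let $D\ge1$. An element $g\in\Gamma\smallsetminus H$ is a
\emph{$D$--overlap} of $H$ if $N_1C(H)\cap gN_1C(H)$ has diameter at
least $D$. The group $H$ is \emph{$D$--accessible} if there are groups
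$1=H_0<H_1<\dots<H_m=H$ with $H_{j+1}=\langle H_j,g_j\rangle$, where
$g_j$ is a $D$--overlap of $H_j$.
\end{defi}

A \emph{slab} is the open region between two planes at distance $3$. A
subset of $\BH^3$ is \emph{unbroken} if it lies on one side of every
slab which it does not meet.

\begin{lem}\label{lem:unbroken}
If $H$ is $D$--accessible, then $HX$ is unbroken.
\end{lem}

\begin{proof}
A chain is unbroken. Suppose $H_jX$ is unbroken, and take a slab
disjoint from $H_{j+1}X$. For $a\in H_{j+1}$, the set $aC(H_j)$ lies on
one side of it. The sets $aC(H_j)$ and $ag_jC(H_j)$ are at distance at
most $2$, so they lie on the same side. As $H_j$ and $g_j$ generate
$H_{j+1}$, the side does not depend on $a$.
\end{proof}

We will also use the following consequence of Fubini's theorem. If
$\nu$ is an $H$--invariant measure on $\BH^3$, and $A$ is an
$H$--invariant set with $\nu(B(y,\rho))\ge\epsilon$ for all $y\in A$,
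then
\begin{equation}\label{eq:fubini}
\epsilon\vol(A/H)\le\vol(B(y,\rho))\,\nu(\BH^3/H).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}\label{sec:proof}

The following two results are proved in sections \ref{sec:closure} and
\ref{sec:planar}. In both, $M=\BH^3/\Gamma$ is closed.

\begin{named}{Proposition \ref{prop:closure}}
There is a universal constant $c_0$ with the following property. If
$0<h\le\min\{1,h(M)\}$, the chain $X$ has at most $h\vol(M)/c_0$
points, and $D\ge c_0/h$, then some small subgroup of $\Gamma$ has no
$D$--overlap.
\end{named}

\begin{named}{Proposition \ref{prop:planar}}
Let $M$ be a rational homology sphere, $X$ a chain, and $H$ a small
subgroup with no $D$--overlap. Put $R=12(D+4)$. Suppose that for every
$x\in\BH^3$ lying over $\{\mu\le\inj\le R\}$, the ball $B(x,D)$ is
contained in a $\Gamma$--translate of $C(H)$. Then $\Gamma$ is not
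normally generated by elements of translation length at most $1$.
\end{named}

We first prove a version of Theorem \ref{thm:main} for closed
manifolds.

\begin{thm}\label{thm:closed}
There is a universal constant $c$ such that the following holds. Let
$M$ be a closed hyperbolic rational homology sphere whose fundamental
group is normally generated by elements of translation length at most
$1$, and let $0<h\le\min\{1,h(M)\}$. Then
$\vol(M_{\le c/h})\ge e^{-c/h}\vol(M)$.
\end{thm}

\begin{proof}
Let $D=c'/h$, with $c'\ge c_0$ a large universal constant, and let
$R=12(D+4)$. Choose a maximal $1$--separated subset $F_1$ of the
nonempty set $\{\mu\le\inj\le R\}$, and a maximal $2R$--separated subset
$F_2$ of $\{\inj>R\}$. Counting disjoint embedded balls gives
$$|F_1|\lesssim\vol(M_{\le R+1}),\qquad |F_2|\lesssim e^{-2R}\vol(M).$$
The set $F_1\cup F_2$ is $2R$--dense in the connected set
$\{\inj\ge\mu\}$. So it is the vertex set of a tree mapped into $M$ with
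edges of length at most $5R$. Lift this tree to $\BH^3$. Let $X$ consist
of points at most a unit apart along the lifted edges, together with a
$\frac13$--dense subset of $B(y,D+2)$ for each lifted point $y$ of
$F_1$. This is a chain, and it can be chosen with
\begin{equation}\label{eq:count}
|X|\lesssim Re^{-2R}\vol(M)+Re^{2D}\vol(M_{\le R+1}).
\end{equation}
Its convex hull contains the balls $B(y,D+1)$. Hence the hypothesis on
balls in Proposition \ref{prop:planar} holds for every $H$, and so every
small subgroup has a $D$--overlap. By Proposition \ref{prop:closure},
$|X|>h\vol(M)/c_0$.

If $c'$ is large, the first term of \eqref{eq:count} accounts for at
most half of this lower bound. Therefore
$\vol(M_{\le R+1})\gtrsim hR^{-1}e^{-2D}\vol(M)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_k$ be the result of $k$--surgery on every component of the link.
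For large $k$ the linking matrix is nonsingular, so $M_k$ is a
hyperbolic rational homology sphere. The meridians normally generate the
link group. In $M_k$ they are homotopic to the cores of the surgery
tori, whose lengths tend to $0$. By Lemma \ref{lem:filling} we may apply
Theorem \ref{thm:closed} to $M_k$ with $h=h(M)/2$ and let $k\to\infty$.
This gives the inequality, with a larger constant.

If $h(M_i)\ge h>0$ along a subsequence, the inequality shows that
$(M_i)_{\le c/h}$ has at least the fraction $e^{-c/h}$ of the volume.
So Benjamini--Schramm convergence to $\BH^3$ forces $h(M_i)\to0$, and
then $\lambda_1(M_i)\to0$ by \eqref{eq:buser}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Otherwise there are link complements $M_i$ with $\vol(M_i)\to\infty$
and $\lambda_1(M_i)\to1$. A uniformly random base frame in $M_i$ defines
an invariant random subgroup of $\PSL_2\mathbb C$; see \cite{A7}. Pass
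to a convergent subsequence. The limit $\Gamma_\infty$ is almost surely
discrete \cite{Ge}, and hence torsion free. By Theorem \ref{thm:main} it
is nontrivial with positive probability.

Gekhtman and Levit \cite{GL} proved that an invariant random subgroup of
$\PSL_2\mathbb C$ which is almost surely discrete and infinite has
expected critical exponent greater than $1$. A torsion free group with
critical exponent $d>1$ has a quotient whose spectrum begins at
$d(2-d)<1$ \cite{Su}. Apply this to $\Gamma_\infty$ conditioned to be
nontrivial. We obtain $\eta,\rho>0$ such that, with positive
probability, the $\rho$--ball about the base point of
$\BH^3/\Gamma_\infty$ supports a function of Rayleigh quotient less than
$1-\eta$.

This is an open condition, so it holds at a definite fraction of the
points of $M_i$ for large $i$. As $\vol(M_i)\to\infty$, two of these
balls are disjoint. Thus $\lambda_1(M_i)<1-\eta$, a contradiction.
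\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Three facts on convex hulls}\label{sec:hulls}

\subsection{Subgroups with few generators}
The first fact guarantees that a hull does not suddenly cover $M$ when
one generator is added. Its proof adapts the shrinkwrapping of Calegari
and Gabai \cite{CG}, in the CAT$(-1)$ form of Soma \cite{So} and Choi
\cite{Ch}, to the inside of a mean convex domain.

\begin{prop}\label{prop:few}
If $\vol(M)\ge5$ and $H<\Gamma$ has rank $r\le h\vol(M)/20\pi$, then $H$
is small.
\end{prop}

We may assume that $H$ is non-elementary. Let $a_1,\dots,a_r$ generate
it, and let $A<H$ be the stabilizer of the axis of $a_1$. After
reordering, and multiplying generators by $a_2$ if necessary, we may
assume $a_2,\dots,a_r\notin A$.

Call a three-element subset of $H$ a \emph{triangle} if it does not lie
in one left coset of $A$. Choose $p$ on the axis of $a_1$ such that
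$gp,g'p,g''p$ are not collinear for any triangle $\{g,g',g''\}$. This
excludes only countably many $p$. Indeed, for each triangle collinearity
is an analytic condition on $p$ which does not hold identically: if the
three cosets are distinct it fails near an end of the axis, and if two
coincide it requires a point of one translate of the axis to lie on
another.

We consider finite 2--complexes $Y$ with one vertex, whose edges and
faces are $H$--orbits of pairs and of triangles. Sending the vertex to
$p$ and straightening gives a map $f\colon Y\to M$. Let $Y_0$ be the
union of the at most $2r-1$ triangles $\{1,a_2,b\}$, where $b\ne a_2$ is
one of the $a_i^{\pm1}$. Call $Y$ \emph{admissible} if it is obtained
from $Y_0$ by successively adding triangles which have at least two
sides already present. For such $Y$:
\begin{itemize}
\item $\pi_1(Y)$ is generated by $r$ elements;
\item every edge lies in a face;
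\item the link of the vertex is connected, and contains the two
opposite directions given by $a_1^{\pm1}$.
\end{itemize}
Any finite set of triangles lies in an admissible complex. To see this,
consider the set consisting of $1$ and all $g$ such that $\{1,g\}$ is an
edge of an admissible complex. It is closed under
$(g,g')\mapsto g^{-1}g'$. This is clear unless $g,g'\in A$, and in that
case $g^{-1}g'=(a_2^{-1}g)^{-1}(a_2^{-1}g')$. So the set is all of $H$.

\begin{lem}\label{lem:shrink}
Let $Y$ be admissible, and let $U\subsetneq M$ be a compact connected
smooth domain whose boundary has positive mean curvature and whose
interior contains $f(Y)$. Then some set $E\subset U$ with
$P(E)<(4r-2)\pi$ contains a neighborhood of $f(Y)$.
\end{lem}

\begin{proof}
A theorem of Alexander, Berg and Bishop \cite{ABB} implies that a
hyperbolic 3--manifold with smooth boundary is locally CAT$(-1)$ if the
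boundary is nowhere strictly concave. This applies to $U$. So $U$ is
irreducible and $\pi_1(U)$ contains no $\BZ^2$. By Thurston's
hyperbolization theorem \cite{Ka}, the interior of $U$ admits a complete
hyperbolic metric.

Let $\hat U$ be the cover of $U$ corresponding to $f_*\pi_1(Y)$, and
$Q\subset\hat U$ the image of the lift of $f$. By tameness, $Q$ lies in
the interior of a compact core $W$ of the interior of $\hat U$. The
components of $\D W$ have positive genus, and their genera add up to at
most $b_1(W)\le r$.

Let $Z$ be the completion of $\hat U\smallsetminus Q$ in its path
metric. We claim that $Z$ is locally CAT$(-1)$. Only points over $Q$
need to be checked. Near $x\in Q$, the set $Q$ is the cone over a finite
union $L\subset\BS^2$ of great circle arcs. Each preimage of $x$ in $Y$
contributes to $L$ a connected set containing two antipodal points: a
great circle, a union of half circles with common ends, or the image of
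the link of the vertex. So no component of $L$ lies in an open
hemisphere.

A point of $Z$ over $x$ has a neighborhood isometric to a ball in the
hyperbolic cone over the completion $\Delta$ of a component of
$\BS^2\smallsetminus L$. The polygonal surface $\Delta$ is locally
CAT$(1)$. By \cite[II.3.14, II.4.16]{BH} it suffices to exclude a simple
closed geodesic in $\Delta$ of length less than $2\pi$. Such a curve
lies over an open hemisphere. The union of $L$ with the opposite closed
hemisphere is connected, so the part of $\Delta$ over the open
hemisphere has simply connected components. The curve therefore bounds
a disk of area less than $2\pi$ with all interior angles at least $\pi$.
This contradicts Gauss--Bonnet and proves the claim.

Triangulate each component of $\D W$ with one vertex. This uses at most
$4r-2$ triangles in all. Straighten the edges in $Z$. By Reshetnyak's
majorization theorem \cite{Re}, a geodesic triangle in a CAT$(-1)$ space
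is spanned by a 1--Lipschitz image of its comparison triangle in
$\BH^2$. So $\D W$ is homotopic in $Z$ to a Lipschitz cycle $z$ of area
less than $(4r-2)\pi$. We use the geodesic homotopy, which is Lipschitz.

Outside a finite union of segments, $Q$ is locally a plane. Let $N$ be a
thin open neighborhood of these segments, so that $P(N)$ is as small as
we wish. Over the rest of $Q$, the space $Z$ is a smooth manifold with
boundary. Composing with the short time flow of an inward pointing
vector field supported near there, we arrange that the homotopy misses
$Q\smallsetminus N$, while $\area(z)+P(N)<(4r-2)\pi$.

Now $W$ and the homotopy form a 3--chain in $\hat U$ with boundary $z$.
Its multiplicity is a compactly supported integer valued function $u$.
It equals $1$ near $Q\smallsetminus N$, and its total variation,
including any jump along $\D\hat U$, is at most $\area(z)$. Let $E$ be
the projection of $\{u\ne0\}\cup N$ to $U$. The coarea formula, applied
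to the push-forward of $|u|+1_N$, gives $P(E)\le\area(z)+P(N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Call $E\subset M$ \emph{cheap} if $P(E)<4\pi r$ and
$\vol(E)\le\vol(M)/2$. By the definition of $h(M)$, a cheap set has
volume at most $\vol(M)/5$. We show by induction that, for admissible
$Y$, some neighborhood of $f(Y)$ lies in a cheap set of perimeter less
than $(4r-2)\pi$.

Triangles have area less than $\pi$, so for $Y_0$ a thin neighborhood
will do. Suppose $Y$ is obtained by adding one triangle to a complex for
which the claim holds. Adding a thin neighborhood of the triangle gives
a cheap set $E$ containing an open set $O\supset f(Y)$. Choose a compact
smooth neighborhood $E'\subset O$ of $f(Y)$, and a vector field $\xi$
with $|\xi|\le1$ which is the outer unit normal along $\D E'$. Choose a
smooth function $\phi>0$ with $\phi>\dive\xi$ on $E'$, and so small
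outside $O$ that $P(E)+\int_{M\smallsetminus O}\phi<4\pi r$.

Let $U$ minimize $P(U)-\int_U\phi$ among sets of volume at most
$\vol(M)/2$. Comparison with $E$ shows that $U$ is cheap. So the volume
constraint is inactive, and by the regularity theory for prescribed mean
curvature \cite{Ma,Mo}, $U$ is a smooth domain whose boundary has mean
curvature $\phi$. The set $U\cup E'$ is also a competitor, and the
divergence theorem gives
$$P(U\cup E')-P(U)\le\int_{E'\smallsetminus U}\dive\xi .$$
Minimality now forces $E'\subset U$. Lemma \ref{lem:shrink}, applied to
the component of $U$ containing $f(Y)$, completes the induction.

Take finitely many nondegenerate tetrahedra with vertices in $Hp$. A
neighborhood of the images of their faces lies in a cheap set. Add the
images of the tetrahedra to it one at a time. The perimeter does not
increase, and each step adds volume less than
$1.02<\frac3{10}\vol(M)$, so the set stays cheap. Up to a null set, the
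closed convex hull of $Hp$ is a countable union of such tetrahedra. Its
image therefore has volume at most $\vol(M)/5$, and this hull contains
the convex hull of the limit set.
\end{proof}

\subsection{The size of a hull}
From now on $X$ is a chain with $n$ points.

\begin{prop}\label{prop:size}
If $H$ is small and $HX$ is unbroken, then
$$s(H)\lesssim n+\chi_-(H)/h\qquad\text{and}\qquad
\rank(H)\lesssim1+s(H).$$
\end{prop}

\begin{proof}
Write $C=C(H)$. Every point of $\D C$ outside the discrete set $HX$ is
interior to a segment in $\D C$. So, as for the convex core
\cite{Th,EM}, $\D C/H$ is intrinsically a hyperbolic surface, now with
at most $n$ cone points. Hence
$$\area(\D C/H)\le4\pi\chi_-(H)+2\pi n .$$

Let $C'\subset C$ be the convex hull of the limit set, or a point if
$H=1$. If $C'$ has interior, consider the multiplicity of the map
$C'/H\to M$. This is an integer valued function on $M$ of total
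variation at most $\area(\D C'/H)=4\pi\chi_-(H)$. Since $H$ is small,
its superlevel sets have at most half the volume of $M$. Summing over
them gives $\vol(C'/H)\le4\pi\chi_-(H)/h$.

Let $d$ be the distance to $C'$. The vector field $\tanh(d)\nabla d$
vanishes on $C'$ and has divergence at least $1$ elsewhere, because
$\Delta d\ge2\tanh d$. So $\vol((C\smallsetminus C')/H)\le\area(\D C/H)$.
Altogether, the measure $\nu=\vol|_C+\area|_{\D C}$ satisfies
$$\nu(\BH^3/H)\lesssim n+\chi_-(H)/h .$$

We claim that there is a universal $\rho$ such that
$\nu(B(x,\rho))\ge1/\rho$ whenever $x\in C$ and $d(x,HX)\ge\rho$. If
not, take counterexamples with $\rho\to\infty$ and move $x$ to a fixed
point. After passing to a subsequence, the closures of the sets $HX$
converge to a subset of the sphere at infinity whose convex hull
contains $x$. If this subset has three or more points, the sets $C$
contain totally geodesic disks of a fixed size at bounded distance from
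$x$. Each unit segment normal to such a disk lies in $C$ or meets
$\D C$, so $\nu$ is bounded below nearby. If the subset has two points,
then $HX$ is eventually not unbroken. This proves the claim.

Every point of $N_1C$ thus lies either in $N_{\rho+1}(HX)$, which has
volume $\lesssim n$ modulo $H$, or at the center of a $(\rho+1)$--ball
of $\nu$--measure at least $1/\rho$. The first inequality follows from
\eqref{eq:fubini}.

For the second, we may assume $H$ non-elementary. Choose a maximal
$\mu$--separated set among the points of $C/H$ outside the tubes of
$\BH^3/H$. It has $\lesssim s(H)$ points. Join them by all geodesic
segments of length at most $3\mu$. By the choice of $\mu$, a point of
$\BH^3$ is within $\mu$ of at most one lift of a tube. Add the cores of
the tubes meeting $C/H$, and join each of our points to the core of the
tube within $\mu$ of it, if there is one. The resulting graph has
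$\lesssim s(H)$ edges, and every loop in $C/H$ based at a vertex can be
homotoped into it.
\end{proof}

\subsection{Long overlaps and the Euler characteristic}

\begin{prop}\label{prop:euler}
If $G$ is small and $D$--accessible, then
$$\chi_-(G)\lesssim\frac{s(G)+n}{D}.$$
\end{prop}

The number of overlaps used to build $G$ is not controlled, and they may
satisfy many relations. We therefore measure their contributions by von
Neumann dimension. The model is the principle, used by Gaboriau
\cite{Ga1} and by Peterson and Thom \cite{PT}, that adjoining $g$ to $H$
contributes nothing when $H\cap gHg^{-1}$ is infinite. Our overlaps may
be bounded. To make up for this we add a sparse random family of convex
sets, which have unbounded intersection with both sides of a definite
fraction of the overlaps. Poisson processes serve a related purpose in
\cite{FMW}.

Fix once and for all a compact hyperbolic 3--manifold $K/\Lambda$ with
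nonempty totally geodesic boundary, such that distinct boundary planes
of the convex set $K\subset\BH^3$ are at distance at least $12$. To find
one, start with a closed totally geodesic orientable surface immersed in
a closed hyperbolic manifold. By subgroup separability \cite{Ag3} it
lifts to a finite cover with an embedded collar of width $6$. Cut along
this lift. Constants depending only on $K$ and $\Lambda$ count as
universal.

\begin{lem}\label{lem:catch}
Let $Z\subset\BH^3$ be unbroken, with closed convex hull $C$. If the
interior of $K$ meets $C$, then $K$ meets $Z$ or $K\cap C$ is unbounded.
\end{lem}

\begin{proof}
Suppose not, and take $o\in C$ in the interior of $K$. The complement of
$K$ is a union of open half-spaces. Let $B_1,B_2,\dots$ be those which
meet $Z$. There are at least two, since $o\in C$. There are finitely
many, since their boundaries meet the compact set $K\cap C$. Let $q_i$
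be the point of $\D B_i$ nearest to $o$, and number so that
$\ell=d(o,q_1)$ is largest. Then $\ell\ge6$.

Let $q\in[o,q_1]$ be at distance $3$ from $q_1$, and let $B\supset B_1$
be the half-space whose boundary is perpendicular to $[o,q_1]$ at $q$.
Suppose $y\in B\cap B_i$ with $i\ne1$. The triangles $oqy$ and $oq_iy$
have angles at least $\pi/2$ at $q$ and $q_i$, unless they degenerate.
So there are $z,z_i\in[o,y]$ within distance $1$ of $q,q_i$
respectively. We have $d(o,z)\ge\ell-4$ and $d(o,z_i)\le\ell+1$, and
$[z_i,y]\subset N_1B_i$ by convexity. Hence $d(z,B_i)\le6$ and
$d(q_1,B_i)\le10$, which is impossible.

So the slab between $\D B$ and $\D B_1$ misses $Z$ and separates
$Z\cap B_1$ from $Z\cap B_2$. This contradicts the hypothesis.
\end{proof}

We recall the dimension theory we need; see \cite{Ga2}. Let a countable
group $G$ act on a probability space, preserving the measure. A
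\emph{random subspace} is a closed subspace $S\subset\ell^2(G)^k$
depending measurably and equivariantly on the sample point. If $\Pi_S$
is the orthogonal projection and $e_1,\dots,e_k$ are the basis vectors
at the identity, put
$$\dim S=\mathbb E\sum_i\langle\Pi_Se_i,e_i\rangle .$$
This dimension is monotone, additive under orthogonal sums, and
satisfies the rank--nullity formula for bounded equivariant operators,
with images replaced by their closures.

\begin{lem}\label{lem:sample}
Let $T\colon\ell^2(G)\to\ell^2(G)^k$ be bounded, equivariant and not
random. Let $A\subset G$ be an equivariant random set with
$\mathbb P(1\in A)=p$. Then
$$p\,\dim\overline{T\ell^2(G)}\ \le\ \dim\overline{T\ell^2(A)}\ \le\ p.$$
\end{lem}

\begin{proof}
The upper bound holds because $\dim\ell^2(A)=p$. Let $\Pi$ be the
projection onto $(\ker T)^\perp$. By rank--nullity we may replace $T$ by
$\Pi$. The operator $\Pi1_A\Pi$ is a positive contraction with range in
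$\Pi\ell^2(A)$. So $\dim\overline{\Pi\ell^2(A)}$ is at least
$$\mathbb E\langle\Pi1_A\Pi\delta_1,\delta_1\rangle
=\sum_{a\in G}\mathbb P(a\in A)\,|\langle\Pi\delta_1,\delta_a\rangle|^2
=p\,\dim\Pi\ell^2(G).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
Let $1=H_0<\dots<H_m=G$ and $g_j$ be as in the definition of
accessibility, and write $C_j=C(H_j)$. Every $H_j$ is small, so it acts
cocompactly on $C_j$. We may assume $m\ge1$.

\medskip\noindent{\bf Step 1: a filtered Hilbert space.}
The manifold $C_m/G$ collapses to a 2--complex. So $G$ has a
presentation with $k$ generators and $k'$ relations, where
$k-k'=1-\chi(C_m/G)$. Identify $\ell^2(G)^k$ with the space of $\ell^2$
1--chains on the Cayley graph, and let $\mathcal H$ be the orthogonal
complement of the finite cycles. These are spanned by the translates of
the relators, so
$$\dim\mathcal H\ge\max\{0,k-k'\}\ge\chi_-(G).$$
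For $a,b\in G$ let $v(a,b)$ be the projection to $\mathcal H$ of any
edge path from $a$ to $b$. Then $v$ is equivariant and
$v(a,b)+v(b,b')=v(a,b')$. For fixed $g$, the map
$\delta_a\mapsto v(a,ag)$ extends to a bounded operator on $\ell^2(G)$.
In particular $v(a,ag)\to0$ weakly as $a$ leaves every finite set.

Let $W_j$ be the closed span of the vectors $v(a,b)$ with
$a^{-1}b\in H_j$. Then $W_0=0$ and $W_m=\mathcal H$, and $W_{j+1}$ is
the closed span of $W_j$ and the vectors $v(a,ag_j)$, $a\in G$.

\medskip\noindent{\bf Step 2: random slices.}
Fix $o\in K$, and $\rho\ge1$ such that $\Lambda o$ is $\rho$--dense in
$K$. Take a Poisson process on $\PSL_2\mathbb C/\Lambda$ whose intensity
is $1/D$ times a fixed invariant measure. Each point $g\Lambda$ of the
process gives a \emph{slice} $gK$, with \emph{nodes} $g\Lambda o$. The
law of the process is invariant under $G$. With a suitable normalization
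of the measure, the expected number of nodes in a Borel set $B$ is
$\vol(B)/D$.

Let $A_j$ be the set of $a\in G$ such that the interior of some slice
meets both $aC_j$ and $ag_jC_j$. We claim that
\begin{equation}\label{eq:prob}
\mathbb P(1\in A_j)\gtrsim1 .
\end{equation}
For a unit tangent vector $w$, consider the translates of $K$ whose
interior contains the closed unit ball about the base point of $w$, but
which miss the point at distance $3$ in the direction $w$. They form a
nonempty open set, whose measure $\kappa>0$ does not depend on $w$. The
convex set $N_1C_j\cap g_jN_1C_j$ contains a segment of length $D$. Take
its tangent vectors at intervals of length $3$. The corresponding sets
of translates are disjoint, because a geodesic which leaves a convex set
does not return. So $\mathbb P(1\in A_j)\ge1-e^{-\kappa/3}$.

\medskip\noindent{\bf Step 3: a random subspace.}
Choose a bounded Borel fundamental domain $F$ for $G$ on $N_\rho C_m$,
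and define $\gamma\colon N_\rho C_m\to G$ by $x\in\gamma(x)F$. Let $S$ be
the closed span of
\begin{enumerate}
\item the vectors $v(\gamma(x),\gamma(y))$, where $x,y\in N_\rho C_m$ are
nodes of the same slice and $d(x,y)\le3\rho$, and
\item the vectors $v(\gamma(x),a)$, where $x$ is a node, $a\in G$, and
$d(x,aX)\le\rho$.
\end{enumerate}
Each of these is of the form $v(b,bg)$ with $g$ in a fixed finite set.
Apply the upper bound of Lemma \ref{lem:sample} for each $g$. It shows
that $\dim S$ is at most the expected number of listed vectors with
$x\in F$. For type (1) this number is
$\lesssim\vol(F)/D\lesssim s(G)/D$, by \eqref{eq:fubini}. For type (2)
it is $\sum_a\vol(F\cap aN_\rho X)/D=\vol(N_\rho X)/D$. Thus
\begin{equation}\label{eq:dimS}
\dim S\lesssim(s(G)+n)/D .
\end{equation}

We claim that
\begin{equation}\label{eq:read}
v(a,ag_j)\in\overline{W_j+S}\qquad\text{for every }a\in A_j .
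\end{equation}
Let $K'$ be a slice as in the definition of $A_j$. Since $K'\cap C_m$ is
connected, any two nodes of $K'$ within $\rho$ of this set are joined by
a sequence of such nodes with steps at most $3\rho$. Fix one of them,
$x_0$. Then $v(\gamma(x),\gamma(x_0))\in S$ for any other one, $x$. It
suffices to show that
$$v(b,\gamma(x_0))\in\overline{W_j+S}\qquad\text{for }b=a\text{ and }
b=ag_j .$$
By Lemmas \ref{lem:unbroken} and \ref{lem:catch} there are two cases.

In the first case $K'$ meets $b'X$ for some $b'\in bH_j$. Take a node
$x$ of $K'$ within $\rho$ of a point of intersection. Then
$v(b,b')\in W_j$, while $v(b',\gamma(x))$ and
$v(\gamma(x),\gamma(x_0))$ lie in $S$.

In the second case $K'\cap bC_j$ is unbounded, and there are nodes
$x_i\to\infty$ of $K'$ within $\rho$ of it. As $H_j$ is cocompact on
$C_j$, after passing to a subsequence we have $\gamma(x_i)=b_ig$, with
$g$ fixed and $b_i\in bH_j$ leaving every finite set. Then
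$$v(b,\gamma(x_0))=v(b,b_i)+v(b_i,b_ig)+v(\gamma(x_i),\gamma(x_0)).$$
The first term lies in $W_j$, the last lies in $S$, and the middle one
tends weakly to $0$. Closed subspaces are weakly closed, so
\eqref{eq:read} follows.

\medskip\noindent{\bf Step 4: counting dimensions.}
Let $S_j$ be the orthogonal complement of $W_j$ in $\overline{W_j+S}$,
so that $S_0=S$ and $S_m=0$. The projection onto $W_{j+1}^\perp$ maps
$S_j$ to a dense subspace of $S_{j+1}$, with kernel $S_j\cap W_{j+1}$.

Let $T_j$ send $\delta_a$ to the projection of $v(a,ag_j)$ onto
$W_j^\perp$. Its image is dense in $W_{j+1}\cap W_j^\perp$, and by
\eqref{eq:read} it maps $\ell^2(A_j)$ into $S_j\cap W_{j+1}$. Lemma
\ref{lem:sample} and \eqref{eq:prob} give
$$\dim S_j-\dim S_{j+1}=\dim(S_j\cap W_{j+1})
\gtrsim\dim W_{j+1}-\dim W_j .$$
Summing over $j$, we get $\dim S\gtrsim\dim\mathcal H\ge\chi_-(G)$.
Together with \eqref{eq:dimS} this proves the proposition.
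\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constructing a hull with short overlaps}\label{sec:closure}

\begin{prop}\label{prop:closure}
There is a universal constant $c_0$ with the following property. If
$0<h\le\min\{1,h(M)\}$, the chain $X$ has at most $h\vol(M)/c_0$
points, and $D\ge c_0/h$, then some small subgroup of $\Gamma$ has no
$D$--overlap.
\end{prop}

\begin{proof}
Let $H$ be small and $D$--accessible, as the trivial group is. By Lemma
\ref{lem:unbroken} and Propositions \ref{prop:size} and
\ref{prop:euler},
$$s(H)\lesssim n+\frac{s(H)+n}{hD}\le n+\frac{s(H)+n}{c_0}.$$
For large $c_0$ this gives $s(H)\lesssim n$, and hence
$\rank(H)\lesssim n$, with constants independent of $c_0$. Increasing
$c_0$ if necessary, we have $\vol(M)\ge5$ and
$\rank(H)+1\le h\vol(M)/20\pi$. So if $g$ is a $D$--overlap of $H$, then
the $D$--accessible group $\langle H,g\rangle$ is small as well, by
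Proposition \ref{prop:few}.

It remains to see that this can be repeated only finitely often. The
injectivity radius of $\BH^3/H$ is at least that of $M$. So the bound
$s(H)\lesssim n$ bounds the diameter of $C(H)/H$ by some $d$ depending
only on $M$ and $n$. Then $H$ is generated by elements moving a fixed
point of $X$ by at most $2d+1$. Only finitely many subgroups of $\Gamma$
have this property.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convex sets and planar surfaces}\label{sec:planar}

The argument of this section follows \cite{La1} and
\cite[Section 6]{PS}. The difference is that our convex set is only
immersed, so that the bound on overlaps has to replace a wide collar.

\begin{prop}\label{prop:planar}
Let $M$ be a rational homology sphere, $X$ a chain, and $H$ a small
subgroup with no $D$--overlap. Put $R=12(D+4)$. Suppose that for every
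$x\in\BH^3$ lying over $\{\mu\le\inj\le R\}$, the ball $B(x,D)$ is
contained in a $\Gamma$--translate of $C(H)$. Then $\Gamma$ is not
normally generated by elements of translation length at most $1$.
\end{prop}

\begin{proof}
Write $C=C(H)$, and index its translates by $\Gamma/H$. Call
$x\in\BH^3$ \emph{thin} if it lies over $M_{\le R}$. We begin with two
observations.
\begin{itemize}
\item[(a)] Every thin point lies in exactly one translate of $C$, and
this translate is a locally constant function of the point.
\item[(b)] If $\gamma\in gHg^{-1}$ is nontrivial and
$d(x,\gamma x)\le2R$, then $x\in gC$.
\end{itemize}
Suppose $B(x,D)\subset gC$. Any translate containing $x$ has diameter at
least $2D$, so it shares a segment of length $D$ with $gC$ and therefore
has the same index. This proves (a) outside the lifts of the tubes. The
boundary of a lifted tube is connected, so one translate contains its
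$D$--neighborhood. By convexity that translate contains the
$D$--neighborhood of the whole lifted tube, and (a) follows there too.
For (b), the points moved at most $2R$ by $\gamma$ form a connected set
of thin points. It contains the axis of $\gamma$, which lies in $gC$.

Assume that the conclusion fails. By (a), the axis of a nontrivial
element of translation length at most $1$ lies in a unique translate,
so the element is conjugate into $H$. Thus $H$ normally generates
$\Gamma$, and the mapping cone of $W=C/H\to M$ is simply connected. The
boundary of $W$ has a component of positive genus, so $H_1(W;\BQ)\ne0$.
Since $H_1(M;\BQ)=0$, we get $H_2(M,W)\ne0$, the relative group being
defined by the mapping cylinder.

By the Hurewicz theorem and transversality, a nonzero class in
$H_2(M,W)$ is represented by a map $f\colon F\to M$ of a compact
connected planar surface, together with a lift of $f|_{\D F}$ to $W$.
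Among all such maps choose one whose number $k$ of boundary components
is least. No boundary curve is null-homotopic in $W$, for otherwise we
could cap it off. As $\pi_2(M)=0$ and $\pi_1(W)$ injects, $k\ge2$.

Lift $f$ to $\tilde f\colon\tilde F\to\BH^3$. The lift to $W$ assigns to
each boundary line $\beta$ of $\tilde F$ a translate
$C_\beta\supset\tilde f(\beta)$. We have:
\begin{itemize}
\item[(c)] If $\beta$ and $\beta'$ are joined by a lift of an embedded
essential arc in $F$, then $C_\beta$ and $C_{\beta'}$ have different
indices.
\end{itemize}
Indeed, otherwise we could homotope the arc into $W$ and cut along it.
This gives one or two planar surfaces with the same total class, each
with fewer than $k$ boundary components.

By (c) and the absence of $D$--overlaps, the axes corresponding to such
$\beta$ and $\beta'$ have no common endpoint. In particular $k\ge3$, and
we may spin an ideal triangulation of $F$ around the boundary to obtain
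a pleated surface \cite{Th}. So we may assume that $F$ is hyperbolic
with geodesic boundary, that $f$ is 1--Lipschitz, and that $\tilde f$
maps each boundary line $\beta$ isometrically to a geodesic in
$C_\beta$. Call a boundary component \emph{long} if its length exceeds
$R$, and \emph{short} otherwise. We show that fewer than $k/2$ are of
either kind, which is absurd.

\medskip\noindent{\bf Long components.} The cut locus of $\D F$ is a
spine with at most $3k-6$ edges. Projecting the two sides of each edge
to the boundary covers $\D F$ by at most $6k-12$ intervals. A lifted
edge lies on the bisector of two boundary lines $\beta,\beta'$ as in
(c). If $d(\beta,\beta')=2u$, the bisector projects to an interval of
$\beta$ of length $2a$, where $\sinh a\sinh u=1$. The point at distance
$t$ from the middle of this interval is at distance
$\operatorname{arcsinh}(\cosh t/\sinh a)$ from the bisector, and this is
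less than $1/2$ if $t\le a-2$. So, if $a\ge2$, a segment of $\beta$ of
length $2a-4$ is mapped into $C_\beta\cap N_1C_{\beta'}$. Hence
$2a\le D+4$. The total length of $\D F$ is therefore less than
$6k(D+4)=kR/2$, and fewer than $k/2$ components are long.

\medskip\noindent{\bf Short components.} Give a short component of
length $\ell$ the width $w$ with $\ell\cosh w=2R$, and give long
components width $0$. We claim that the collars of these widths are
embedded and disjoint. If not, let them grow proportionally from width
zero until the first contact. We obtain lines $\beta,\beta'$ as in (c),
with $\beta$ short, and a point $x\in\tilde F$ within the assigned
widths of both. The generator of the stabilizer of $\beta$ moves $x$ by
at most $2R$. So $\tilde f(x)$ is thin, and it lies in $C_\beta$ by (b).
It also lies in $C_{\beta'}$, either for the same reason or because
$x\in\beta'$. This contradicts (a).

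The collar of a short component has area
$\ell\sinh w=\sqrt{4R^2-\ell^2}\ge R>4\pi$. As $F$ has area $2\pi(k-2)$,
fewer than $k/2$ components are short.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Expanders and the proof of Theorem \ref{thm:expander}}
\label{sec:expander}

Building on Bourgain and Yehudayoff \cite{BY}, Dujmovi\'c, Sidiropoulos
and Wood \cite{DSW} found an infinite family of expander graphs of
bounded degree with \emph{three page book embeddings}. This means that
the vertices are those of a convex polygon $1,\dots,m$, and the edges
fall into three families of non-crossing chords. We feed these graphs
into a construction of Agol \cite{Ag1}.

\begin{proof}[Proof of Theorem \ref{thm:expander}]
Let $\mathcal G$ be one of these graphs. Add two more families, made of
the chords $(j-1,j+1)$ with $1<j<m$, for even and for odd $j$. Extend
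each of the five families to a triangulation of uniformly bounded
valence, by triangulating the complementary regions in zigzag fashion.
Adding a vertex $0$ and the triangle $(0,1,m)$, we get triangulations
$T_1,\dots,T_5$ of an $(m+1)$--gon. Let $T_0$ be the triangulation whose
diagonals all end at $0$.

One passes from $T_i$ to $T_0$ by repeatedly flipping a diagonal
opposite to $0$. This \emph{stack} of flips has one flip, in the
quadrilateral $(0,a,b,c)$, for each triangle $(a,b,c)$ of $T_i$ which
avoids $0$. The loop $T_0,T_1,T_0,T_2,\dots,T_5,T_0$ consists of ten
stacks, and no diagonal persists throughout it.

Double the polygon and puncture the resulting sphere at the midpoints of
the sides. Triangulations become pants decompositions, and flips become
elementary moves. To each move Agol assigns a \emph{block}, made of two
regular ideal octahedra and bounded by four totally geodesic
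thrice-punctured spheres. Gluing the blocks along the loop gives a
complete hyperbolic structure on the mapping torus with the pants curves
removed \cite{Ag1}.

Each triangle $(j-1,j,j+1)$, $1\le j<m$, occurs in the loop. At one
occurrence of each, change the gluing of the corresponding
thrice-punctured sphere by the half twist exchanging the punctures on
the sides $(j-1,j)$ and $(j,j+1)$. Call the resulting manifold $N$. Its
monodromy fixes the puncture on $(m,0)$. It permutes the other $m$
punctures cyclically, being a product of all adjacent transpositions,
each taken once. So $N$ is the complement in $\BS^3$ of a closed braid
with one component, its axis, and curves lying in fiber disks. The axis
and these curves bound disjoint disks in distinct fibers, and thus form
an unlink. Hence $1/q$--filling on all of them gives knot complements,
which are hyperbolic for large $q$. As $N$ has $10(m-2)$ blocks, by
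Lemma \ref{lem:filling} and \eqref{eq:buser} it suffices to show that
$h(N)\gtrsim1$.

For $j\in\{1,\dots,m\}$, let $N_j$ be the union of the blocks whose
quadrilateral contains $j$. Their number is uniformly bounded. Moreover
$N_j$ is connected. Within a stack, blocks of adjacent triangles share a
face. Across $T_i$, $i\ge1$, the two blocks of a triangle share a face.
Across $T_0$, the two blocks containing a side $(j,j\pm1)$ not incident
to $0$ share a face. Every block lies in three of the $N_j$, and $N_j$
and $N_{j'}$ share a block whenever $jj'$ is an edge of $\mathcal G$.

The $N_j$ have finite volume and totally geodesic boundary, and fall
into finitely many isometry types. So they satisfy a uniform $L^1$
Poincar\'e inequality. If $u$ is a function on $N$ with mean $u_j$ on
$N_j$, we obtain
$$\sum_j\int_{N_j}|u-u_j|+\sum_{jj'\in\mathcal G}|u_j-u_{j'}|
\lesssim\int_N|\nabla u| .$$
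Since $\mathcal G$ is an expander, the second sum is
$\gtrsim\sum_j|u_j-\bar u|$, where $\bar u$ is a median of the $u_j$.
Hence $\int_N|u-\bar u|\lesssim\int_N|\nabla u|$, that is,
$h(N)\gtrsim1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Various}\label{sec:various}

The sphere entered the proof of Theorem \ref{thm:main} only through two
facts: a link group is normally generated by meridians, and a link has
long surgeries which are rational homology spheres. Proposition
\ref{prop:closure} uses neither, and it needs no bound on the
injectivity radius. It may be useful elsewhere as a uniform way to
enlarge a subgroup to a malnormal convex cocompact one.

Our arguments do not locate the number in \eqref{eq:limsup}.

\begin{quest}
What is $\limsup\lambda_1(M)$ as $M$ ranges over knot complements of
volume tending to infinity? Is it the same for links?
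\end{quest}

The Heegaard genus $g$ of a hyperbolic 3--manifold satisfies
$h(M)\vol(M)\lesssim g$. So a positive answer to the next question
would give a topological explanation of Theorem \ref{thm:main}.

\begin{quest}
If knot complements $M_i$ Benjamini--Schramm converge to $\BH^3$, is the
tunnel number of the knots $o(\vol(M_i))$?
\end{quest}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{A7} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander,
N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of
$L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math.
185 (2017).

\bibitem{Ag1} I.~Agol, \emph{Small 3-manifolds of large genus}, Geom.
Dedicata 102 (2003).

\bibitem{Ag2} I.~Agol, \emph{Tameness of hyperbolic 3-manifolds},
arXiv:math/0405568.

\bibitem{Ag3} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. 18
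(2013).

\bibitem{ABB} S.~Alexander, I.~Berg and R.~Bishop, \emph{Geometric
curvature bounds in Riemannian manifolds with boundary}, Trans. Amer.
Math. Soc. 339 (1993).

\bibitem{BY} J.~Bourgain and A.~Yehudayoff, \emph{Expansion in
$\mathrm{SL}_2(\mathbb R)$ and monotone expanders}, Geom. Funct. Anal. 23
(2013).

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem{BD} J.~Brock and N.~Dunfield, \emph{Injectivity radii of
hyperbolic integer homology 3-spheres}, Geom. Topol. 19 (2015).

\bibitem{Bu} P.~Buser, \emph{A note on the isoperimetric constant}, Ann.
Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{CG} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the
taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Ca} R.~Canary, \emph{A covering theorem for hyperbolic
3-manifolds and its applications}, Topology 35 (1996).

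\bibitem{Ch} S.~Choi, \emph{The PL-methods for hyperbolic 3-manifolds to
prove tameness}, arXiv:math/0602520.

\bibitem{DSW} V.~Dujmovi\'c, A.~Sidiropoulos and D.~Wood, \emph{Layouts
of expander graphs}, Chicago J. Theoret. Comput. Sci. (2016).

\bibitem{EM} D.~Epstein and A.~Marden, \emph{Convex hulls in hyperbolic
space, a theorem of Sullivan, and measured pleated surfaces}, London
Math. Soc. Lecture Note Ser. 111, 1987.

\bibitem{FMW} M.~Fr\c{a}czyk, S.~Mellick and A.~Wilkens,
\emph{Poisson--Voronoi tessellations and fixed price in higher rank},
preprint, 2023.

\bibitem{FPS} U.~Fuchs, J.~Purcell and J.~Stewart, \emph{Constructing
knots with specified geometric limits}, arXiv:2202.01377.

\bibitem{FKP} D.~Futer, E.~Kalfagianni and J.~Purcell, \emph{On
diagrammatic bounds of knot volumes and spectral invariants}, Geom.
Dedicata 147 (2010).

\bibitem{Ga1} D.~Gaboriau, \emph{Co\^ut des relations d'\'equivalence et
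des groupes}, Invent. Math. 139 (2000).

\bibitem{Ga2} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations
d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

\bibitem{GL} I.~Gekhtman and A.~Levit, \emph{Critical exponents of
invariant random subgroups in negative curvature}, Geom. Funct. Anal. 29
(2019).

\bibitem{Ge} T.~Gelander, \emph{Kazhdan--Margulis theorem for invariant
random subgroups}, Adv. Math. 327 (2018).

\bibitem{Ka} M.~Kapovich, \emph{Hyperbolic manifolds and discrete
groups}, Birkh\"auser, 2001.

\bibitem{KP} A.~Kent and J.~Purcell, \emph{Spacious knots}, Math. Res.
Lett. 25 (2018).

\bibitem{KS} A.~Kent and J.~Souto, \emph{Geometric limits of knot
complements, II: Graphs determined by their complements},
arXiv:0904.2332.

\bibitem{La1} M.~Lackenby, \emph{Attaching handlebodies to 3-manifolds},
Geom. Topol. 6 (2002).

\bibitem{La2} M.~Lackenby, \emph{Spectral geometry, link complements and
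surgery diagrams}, Geom. Dedicata 147 (2010).

\bibitem{Le} M.~Ledoux, \emph{A simple analytic proof of an inequality by
P.~Buser}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{LLR} D.~Long, A.~Lubotzky and A.~Reid, \emph{Heegaard genus and
property $\tau$ for hyperbolic 3-manifolds}, J. Topol. 1 (2008).

\bibitem{Ma} F.~Maggi, \emph{Sets of finite perimeter and geometric
variational problems}, Cambridge Univ. Press, 2012.

\bibitem{Mo} F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces
in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring
of affiliated operators}, Invent. Math. 185 (2011).

\bibitem{PS} J.~Purcell and J.~Souto, \emph{Geometric limits of knot
complements}, J. Topol. 3 (2010).

\bibitem{Re} Yu.~Reshetnyak, \emph{Inextensible mappings in a space of
curvature no greater than $K$}, Siberian Math. J. 9 (1968).

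\bibitem{So} T.~Soma, \emph{Existence of ruled wrappings in hyperbolic
3-manifolds}, Geom. Topol. 10 (2006).

\bibitem{St} J.~Stallings, \emph{Topology of finite graphs}, Invent.
Math. 71 (1983).

\bibitem{Su} D.~Sullivan, \emph{Related aspects of positivity in
Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Th} W.~Thurston, \emph{The geometry and topology of
three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
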